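\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb, times}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Diff}{Diff}
\newcommand{\Proj}{\mathbb{CP}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\Graph}{\mathcal{G}}
\newcommand{\Fbar}{\overline{F}}
\newcommand{\be}{\begin{enumerate}}
\newcommand{\ee}{\end{enumerate}}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{subsection}

\title{Symplectomorphic surfaces of general type from pencil pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that complete intersection surfaces of general type with different multidegrees can be diffeomorphic, and even symplectomorphic. We also show that the diffeomorphic $abc$-surfaces of Catanese and Wajnryb are canonically symplectomorphic. So the canonical symplectic structure of a simply connected surface does not determine its deformation type, which answers a question of Catanese.
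\end{abstract}
\maketitle

\section{Introduction}

This article gives a way to prove that two algebraic surfaces are symplectomorphic without joining them by a family of varieties. It starts from the \emph{pencil pairs} of Avdek \cite{Avdek}: when two varieties have the same hyperplane section and base locus, their Lefschetz pencils give two positive factorizations of a single mapping class. In \cite{Avdek}, pairs with different Euler characteristics produce relations which change the number of Dehn twists. We study pairs of surfaces with equal Euler characteristics. If the monodromy is large enough, high powers of the two factorizations turn out to be Hurwitz equivalent, and this identifies high-degree cyclic covers of the two surfaces.

Our main application is to complete intersections. For a multidegree $\vec d=(d_1,\dots,d_r)$, let $X(\vec d)\subset\Proj^{r+2}$ be a smooth complete intersection surface with its Fubini-Study form, and put
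\begin{equation*}
\delta=\prod d_i,\quad \sigma_1=\sum(d_i-1),\quad \sigma_2=\sum(d_i^2-1).
\end{equation*}
The canonical bundle of $X(\vec d)$ is $\bigO(\sigma_1-3)$ and its Euler characteristic is $\frac{\delta}{2}\left((\sigma_1-3)^2+\sigma_2-3\right)$. For surfaces of general type, the triple $(\delta,\sigma_1,\sigma_2)$ is equivalent to the total degree, Pontryagin class, and Euler characteristic. In $\dim_\C\geq3$, Sullivan's conjecture predicts that these invariants classify complete intersections up to diffeomorphism, cf. \cite{CN}. Diffeomorphic examples with different multidegrees in higher dimensions go back to Libgober and Wood \cite{LW}.

Those results rest on surgery theory, which is not available for smooth $4$-manifolds. Ebeling \cite{Ebeling} found complete intersection surfaces which are homeomorphic but not diffeomorphic. To our knowledge it has remained open whether the smooth structure, or even the symplectic structure, of a complete intersection surface of general type determines its multidegree. Neither does.

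\begin{thm}\label{Thm:Main}
Suppose that $\vec d^{\,+}$ and $\vec d^{\,-}$ have the same $\delta$, $\sigma_1$, and $\sigma_2$. Then for every sufficiently large $D$, the surfaces $X(\vec d^{\,+},D)$ and $X(\vec d^{\,-},D)$ are symplectomorphic. For example, this applies to
\begin{equation*}
X(2,2,2,5,8,8,D)\subset\Proj^{9}\quad\text{and}\quad X(4,4,4,4,10,D)\subset\Proj^{8}.
\end{equation*}
The number of multidegrees which give one symplectic $4$-manifold of general type is unbounded.
\end{thm}

So the analogue of Sullivan's conjecture for surfaces holds, symplectically, once one equation of high degree is added. Our lower bound on $D$ is not effective. We do not decide whether the extra equation is needed, or whether these surfaces are deformation equivalent.

A second application does separate symplectomorphism from deformation equivalence. On a surface with ample canonical bundle, K\"ahler forms in the canonical class define a \emph{canonical symplectic structure}. Catanese \cite{Catanese} showed that Manetti's diffeomorphic, deformation inequivalent surfaces \cite{Manetti} are canonically symplectomorphic. These are not simply connected, and he asked what happens in the simply connected case.

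The test case has been the \emph{$abc$-surfaces} $S_{a,b,c}$. They are the smooth $(\Z/2)^2$-covers of $\Proj^1\times\Proj^1$ given by
\begin{equation*}
z^2=f(x,y),\quad w^2=g(x,y),\qquad \deg f=(2a,2b),\quad \deg g=(2c,2b).
\end{equation*}
Their canonical bundles are pulled back from $\bigO(a+c-2,2b-2)$. Catanese and Wajnryb \cite{CW} proved that for $a,b,c\geq2$ the diffeomorphism type depends only on $b$ and $a+c$. They also found arbitrarily large collections of these simply connected surfaces, with common $b$ and $a+c$, no two of which are deformation equivalent. Braid monodromy computations later suggested that the canonical symplectic structures might differ \cite{CLW}. In fact they agree.

\begin{thm}\label{Thm:abc}
Let $b\geq2$, $a,c\geq1$, and $p,q>0$. Equip $S_{a,b,c}$ with a K\"ahler form in the class pulled back from $\bigO(p,q)$. Its symplectomorphism type depends only on $a+c$, $b$, $p$, and $q$.
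\end{thm}

Applying this to the collections of \cite{CW} answers Catanese's question.

\begin{cor}
For every $h$ there are $h$ simply connected surfaces with ample canonical bundle which are canonically symplectomorphic and pairwise not deformation equivalent.
\end{cor}

Both proofs rely on results about framed mapping class groups due to Calderon-Salter, Portilla Cuadrado-Salter, Kawazumi, and Randal-Williams. These are stated in \S\ref{Sec:Framings}. The general method is in \S\ref{Sec:Method}, and the two theorems are proved in \S\ref{Sec:CI} and \S\ref{Sec:abc}.

\subsection{Conventions}

Varieties are defined over $\C$. Multidegrees are unordered, and entries equal to $1$ may be inserted or deleted freely. The Fubini-Study form represents $c_1(\bigO(1))$. By Moser's theorem, the members of a connected family of smooth polarized varieties are symplectomorphic for any K\"ahler forms in the polarization class. We may therefore always work with a convenient member. The positive Dehn twist along a curve $c$ is $\tau_c$.

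\section{Background}

We first recall what we need about factorizations, framings, and pencils.

\subsection{Hurwitz equivalence}\label{Sec:Hurwitz}

Let $T$ be a union of conjugacy classes in a group $G$. The \emph{Hurwitz monoid} $M(T)$ has a generator $(t)$ for each $t\in T$ and relations
\begin{equation}\label{Eq:Hurwitz}
(s)(t)=(sts^{-1})(s).
\end{equation}
Its elements are words in $T$ up to Hurwitz moves. A word has a length and a product in $G$, and $G$ acts on $M(T)$ by conjugating all letters. The following is essentially Auroux's lemma, cf. \cite{Auroux, CW}.

\begin{lemma}\label{Lemma:Auroux}
Let $W$ be a word and let $\gamma$ lie in the subgroup generated by its letters.
\be
\item If the product of $W$ is central in $G$, then $W$ is central in $M(T)$ and $\gamma W\gamma^{-1}=W$.
\item If a word $U$ has trivial product, then $W\cdot U=W\cdot(\gamma U\gamma^{-1})$.
\ee
\end{lemma}

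\begin{proof}
For a word $V$ with product $v$, Equation \eqref{Eq:Hurwitz} gives $V(t)=(vtv^{-1})V$ and $(t)V=(tVt^{-1})(t)$. The first identity shows that words with central product are central. The elements $\gamma$ satisfying (1), or satisfying (2) for all $U$, form a group. So we may assume that $\gamma=t$ is a letter, and write $W=V(t)$.

In case (1), $v$ commutes with $t$, so $W=(t)V=(tVt^{-1})(t)=tWt^{-1}$. In case (2), $(t)U=(tUt^{-1})(t)=(t)(tUt^{-1})$.
\end{proof}

We will use the classification of Lefschetz fibrations in the following form, cf. \cite[\S8.2]{GS}. Suppose that two Lefschetz fibrations over a disk have Hurwitz equivalent words of Dehn twists, under some identification of reference fibers. Then this identification extends to an isomorphism of fibrations, covering a diffeomorphism of the disk which is isotopic to the identity relative to the boundary. The isomorphism is assembled from local models. So it can be chosen to match given complex Morse charts at the critical points, and given trivializations near the boundaries of the fibers.

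The same holds over $\Proj^1$ for fibrations with closed fibers of genus at least $2$ carrying a multisection with simple positive branch points. The word then lies in the mapping class group of a marked surface, with a half twist for each branch point, and the isomorphism matches the multisections \cite{BH}.

\subsection{Framed mapping class groups}\label{Sec:Framings}

Let $F$ be a compact, connected, oriented surface of genus $g$ with $\partial F\neq\emptyset$, and let $\Fbar$ be the closed surface obtained by capping it off. Write $\Mod(F)=\pi_0\Diff(F,\partial F)$. A \emph{framing} $\xi$ is a trivialization of $TF$, and $\Mod(F,\xi)$ is the stabilizer of its homotopy class relative to $\partial F$.

Freely homotopic framings which agree on $\partial F$ differ by a class in the image of $H^0(\partial F)\to H^1(F,\partial F)$. Since $\Mod(F)$ acts trivially on this image, \emph{the group $\Mod(F,\xi)$ depends only on the free homotopy class of $\xi$}.

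A simple closed curve is \emph{admissible} if it is non-separating and has winding number zero. The twist along such a curve lies in $\Mod(F,\xi)$. A holomorphic $1$-form on $\Fbar$ frames the complement of its zeros. A circle bounding a disk with zeros of total order $m$ then has winding number $\pm(m+1)$.

\begin{thm}\label{Thm:Framed}
The following statements hold.
\be
\item \cite[Theorem B]{CS} Let $g\geq5$ and let $\xi$ come from a holomorphic $1$-form. Suppose that $F$ is a regular neighborhood of a union of admissible curves, any two meeting at most once, whose intersection graph is a tree containing $E_6$. Then their twists generate $\Mod(F,\xi)$.
\item (The stabilization step of \cite[Theorem B]{CS}.) Suppose that $F$ is a regular neighborhood of $F_0\cup c$, where $F_0$ is a connected subsurface of genus at least $5$ and $c$ is an admissible curve meeting $F_0$ in one essential arc. Then $\Mod(F_0,\xi)$ and $\tau_c$ generate $\Mod(F,\xi)$.
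\item \cite[Theorem A]{PS} Let $F$ be the Milnor fiber of an isolated plane curve singularity, not of type $A_n$ or $D_n$, with $g\geq5$. Then its geometric monodromy group is $\Mod(F,\xi)$, where $\xi$ comes from the residue form.
\item \cite{Kawazumi} For $g\geq2$, consider the free homotopy classes of framings with given boundary winding numbers. They form one $\Mod(F)$-orbit unless all of these numbers are odd. In that case they determine spin structures on $\Fbar$, and orbits are classified by the Arf invariant.
\item \cite{RW} The components of the moduli space of framed surfaces diffeomorphic to $F$, with a fixed framing along $\partial F$, are classifying spaces for the groups $\Mod(F,\xi)$. In a stable range, gluing maps between such moduli spaces are integral homology isomorphisms, and each component has the homology of a component $\Omega^\infty_0\mathbb S^{-2}$ of the infinite loop space of the twice desuspended sphere spectrum. The range includes degrees $\leq2$ when $g\geq30$.
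\ee
\end{thm}

\begin{lemma}\label{Lemma:H2}
If $g\geq31$, then $H_2(\Mod(F,\xi);\Z)=0$ and the admissible twists form one conjugacy class in $\Mod(F,\xi)$.
\end{lemma}

\begin{proof}
The space $\Omega^\infty_0\mathbb S^{-2}$ has $\pi_1=\pi_3^s=\Z/24$ and $\pi_2=\pi^s_4=0$. By Hopf's theorem its second homology is $H_2(\Z/24)=0$.

For the second claim, make $\xi$ standard on an annulus around an admissible curve and remove the annulus. This leaves a framed surface of genus $g-1$. Gluing the annulus back is a bijection on components of moduli spaces by Theorem \ref{Thm:Framed}(5). So the complements of any two admissible curves are isomorphic as framed surfaces relative to their boundaries. Such an isomorphism extends to an element of $\Mod(F,\xi)$ taking one curve to the other.
\end{proof}

\subsection{Review of pencil pairs}\label{Sec:Pencils}

Let $Z\subset\Proj^n$ be a smooth surface of degree $\delta$. Let $(s_0,s_1)$ be a Lefschetz pencil of hyperplane sections with base locus $B$, such that $\{s_0=0\}$ is smooth. After rescaling $s_1$, the critical values of $t=s_1/s_0$ lie in the interior of $\Delta=\{|t|\leq\frac12\}$. Choose a linear form $s_2$ which is nowhere zero on $B$. Then
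\begin{equation*}
(x_0,x_1)=(s_0/s_2,\ s_1/s_2)
\end{equation*}
are coordinates near each base point.

Let $F$ be the fiber over $t=\frac12$ with small disks around $B$ removed. The vanishing cycles give a word $W$ of Dehn twists in $\Mod(F)$. Its product is the boundary multitwist $\tau_{\partial F}$, which is central, and its length is $\chi(Z)-2\chi(\Fbar)+\delta$. See \cite[\S2.4]{Avdek}.

For surfaces, the definition in \cite[\S3.1]{Avdek} can be phrased as follows.

\begin{defn}
A \emph{pencil pair} $(Z^\pm,\phi)$ consists of two surfaces with pencils as above and an orientation-preserving diffeomorphism $\phi:(\Fbar^+,B^+)\to(\Fbar^-,B^-)$. We require $\phi$ to be the identity in the coordinate $x_0$ near each base point.
\end{defn}

Using $\phi$, we view $W^+$ and $W^-$ as factorizations of the same element $\tau_{\partial F}\in\Mod(F)$.

\section{Symplectomorphisms from pencil pairs}\label{Sec:Method}

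The method has two parts. In \S\ref{Sec:Powers} we give a criterion for powers of $W^+$ and $W^-$ to be Hurwitz equivalent. In \S\ref{Sec:Cabling} we turn such an equivalence into a symplectomorphism.

\subsection{Powers of factorizations}\label{Sec:Powers}

The next lemma is a variant of the stabilization arguments of Conway-Parker (see the appendix of \cite{FV}), Kharlamov-Kulikov \cite{KK}, and Auroux \cite{Auroux}. What matters for us is that no auxiliary word is added, since powers of a word can be realized algebraically.

\begin{lemma}\label{Lemma:Powers}
Let $T$ be a conjugacy class in a group $G$ with $H_2(G;\Z)=0$. Let $W^\pm$ be words in $T$ with the same length and the same central product. Suppose that the letters of each word generate $G$. Then $(W^+)^D=(W^-)^D$ in $M(T)$ for all sufficiently large $D$.
\end{lemma}

\begin{proof}
Let $\widetilde G$ be the group with generators $(t)$, $t\in T$, and relations \eqref{Eq:Hurwitz}. It surjects onto $G$. An element over $\gamma\in G$ conjugates $(t)$ to $(\gamma t\gamma^{-1})$. Hence the kernel $A$ is central, and length gives an isomorphism $H_1(\widetilde G)\cong\Z$. The exact sequence
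\begin{equation*}
0=H_2(G)\to A\to H_1(\widetilde G)
\end{equation*}
shows that length is injective on $A$. Therefore $W^+=W^-$ in $\widetilde G$.

By Lemma \ref{Lemma:Auroux}(1), $W^+$ is central in $M(T)$ and fixed by $G$. It is divisible by one generator, and so by all of them. Inverting $W^+$ therefore turns $M(T)$ into a group, which must be $\widetilde G$. So two words which agree in $\widetilde G$ agree in $M(T)$ after multiplication by a power of $W^+$. The same is true of $W^-$. We obtain an $N$ such that
\begin{equation*}
W^+(W^+)^N=W^-(W^+)^N,\qquad W^+(W^-)^N=W^-(W^-)^N.
\end{equation*}
Let $D>2N$ and $0\leq i<D$. Either $i\geq N$ or $D-i-1\geq N$, and in both cases
\begin{equation*}
(W^+)^i(W^-)^{D-i}=(W^+)^{i+1}(W^-)^{D-i-1}.
\end{equation*}
These equalities connect $(W^-)^D$ to $(W^+)^D$.
\end{proof}

\subsection{Passing to high-degree hypersurfaces}\label{Sec:Cabling}

Let $Y\subset\Proj^{n+1}$ be the projective cone over $Z$, with new coordinate $w$. Write $Z_D$ for the intersection of $Y$ with a general hypersurface of degree $D$. Up to deformation, this is the $D$-fold cyclic cover of $Z$ used in the cabling construction of \cite[\S4.2]{Avdek}. Note that
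\begin{equation}\label{Eq:ConeCI}
X(\vec d)_D=X(\vec d,D).
\end{equation}

\begin{thm}\label{Thm:Cabling}
Let $(Z^\pm,\phi)$ be a pencil pair for which $(W^+)^D$ and $(W^-)^D$ are Hurwitz equivalent. Then $Z^+_D$ and $Z^-_D$ are symplectomorphic.
\end{thm}

For $D=1$ this is Gompf's uniqueness theorem for pencils \cite{Gompf}, whose use of Thurston's argument we adapt below.

\begin{proof}
We degenerate both surfaces so that they fiber over the same curve away from finitely many cone points. We then compare the degenerations and smooth the cone points.

\emph{Step 1: the degenerations.} Let $\Phi(x)=x_2^D-x_0^D-x_1^D$ and $\Gamma=\{\Phi=0\}\subset\Proj^2$. Define
\begin{equation*}
V^\pm=Y^\pm\cap\{\Phi(s_0,s_1,w)=0\},\qquad \pi^\pm=[s_0:s_1:w]:V^\pm\setminus B^\pm\to\Gamma.
\end{equation*}
The surface $V^\pm$ misses the vertex of $Y^\pm$. The map $\pi^\pm$ is the pullback of the pencil along $\Gamma\to\Proj^1$. That covering is branched only over points with $|t|=1$. So $V^\pm\setminus B^\pm$ is smooth and $\pi^\pm$ is a Lefschetz fibration.

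Near each point of $B^\pm$, the functions $x=(s_0,s_1,w)/s_2$ are coordinates on $Y^\pm$. In these coordinates $V^\pm$ is the cone $\{\Phi(x)=0\}$ and $\pi^\pm$ is projectivization. We identify the punctured cone with the complement of the zero section in $\bigO(-1)|_\Gamma$.

\emph{Step 2: an isomorphism of fibrations.} Both pencils are trivial over the closure of $\Proj^1\setminus\Delta$. Over this disk, extend $\phi$ to an isomorphism of pencils which is the identity in the coordinates $(x_0,x_1)$ near the base points. Pull it back to $\Gamma$. This identifies $\pi^+$ with $\pi^-$ away from the $D$ disks lying over $\Delta$.

Join these disks by arcs to form a single disk $\widehat\Delta\subset\Gamma$. Along the arcs we use the trivializations pulled back from $\Proj^1\setminus\Delta$, so the words of $\pi^\pm$ over $\widehat\Delta$ are $(W^\pm)^D$. By \S\ref{Sec:Hurwitz}, the fibrations over $\widehat\Delta$ are isomorphic. Over $\partial\widehat\Delta$ our two isomorphisms differ by a loop in $\Diff(F,\partial F)$. This loop is contractible \cite{ES}, so they can be glued. We get
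\begin{equation*}
\psi_0:V^+\setminus B^+\to V^-\setminus B^-,\qquad \pi^-\psi_0=h_1\pi^+,
\end{equation*}
where $h_u$, $u\in[0,1]$, is an isotopy of $\Gamma$ supported in $\widehat\Delta$ and starting at the identity.

Lift $h_u$ to unitary automorphisms $\hat h_u$ of $\bigO(-1)|_\Gamma$, using a unitary trivialization over $\widehat\Delta$. By construction we may take $\psi_0$ to be holomorphic near the critical points, and equal to $\hat h_1$ on a neighborhood $\{|x|\leq\rho_0\}$ of each cone point.

\emph{Step 3: straightening near the cone points.} Choose $0<\rho<\rho_0$ and a cutoff function $\beta$ with $\beta(u)=1$ for $u\leq\rho$ and $\beta(u)=0$ for $u\geq\rho_0$. If $\rho$ is small, we can make $\sup|u\beta'(u)|$ as small as we like. For $s\in[0,1]$, set $H_s(x)=\hat h_{s\beta(|x|)}(x)$ near the cone points, and extend by the identity to a diffeomorphism of $V^+\setminus B^+$. Put
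\begin{equation*}
\pi_s=h_s\pi^+H_s^{-1},\qquad \psi=\psi_0H_1^{-1}.
\end{equation*}
Then $\pi_0=\pi^+$ and $\pi_1=\pi^-\psi$. On $\{|x|\leq\rho\}$, every $\pi_s$ is projectivization and $\psi$ is the identity.

Let $\omega^\pm$ be the Fubini-Study forms. Near the cone points the fibers of $\pi^+$ are complex lines, and $\hat h_u$ maps these isometrically and complex linearly to complex lines. The derivative of $H_s$ along such a line differs from that of $\hat h_u$ by $O(|x|\,|\beta'(|x|)|)$. So for suitable $\beta$, the form $\omega^+$ is positive on the fibers of every $\pi_s$. Clearly $\psi^*\omega^-$ is positive on the fibers of $\pi_1$.

\emph{Step 4: a path of forms.} Let $\omega_\Gamma$ be the Fubini-Study form of $\Gamma$. On $\{|x|\leq\rho\}$ we have $\pi_s^*\omega_\Gamma=\frac{i}{2\pi}\partial\bar\partial\log|x|^2$. There we replace $\log|x|^2$ by $m(\log|x|^2)$, where $m$ is smooth, convex, constant near $-\infty$, and equal to the identity above $2\log(\rho/2)$. Call the resulting closed form $\theta_s$. Then $\theta_0=\theta^+$ and $\theta_1=\psi^*\theta^-$, where $\theta^\pm$ is a semipositive curvature form for $\bigO(1)$ on $Y^\pm$.

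Consider the path
\begin{equation}\label{Eq:Path}
\omega^+\ \rightsquigarrow\ \omega^++N\theta_0\ \rightsquigarrow\ \omega^++N\theta_1\ \rightsquigarrow\ \psi^*\omega^-+N\theta_1\ \rightsquigarrow\ \psi^*\omega^-.
\end{equation}
The second segment is $\omega^++N\theta_s$ and the others are linear. On $\{|x|\leq\rho\}$, all of these forms are restrictions of K\"ahler forms on a ball in $\C^3$. Elsewhere each has the shape $\eta+N'\theta_s$, where $N'\geq0$ and $\eta$ is positive on the fibers of $\pi_s$, and
\begin{equation}\label{Eq:Thurston}
(\eta+N'\theta_s)^2=\eta^2+2N'\,\eta\wedge\theta_s.
\end{equation}
The form $\eta\wedge\theta_s$ is positive except at the critical points, where it vanishes. On the first, second, and fourth segments $\eta^2>0$. On the third, $\eta$ is K\"ahler near the critical points. By compactness, the entire path is symplectic when $N$ is large. Fix such an $N$.

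\emph{Step 5: smoothing.} Let $\kappa$ be a cutoff function of $|x|$, supported in the balls $\{|x|<\rho\}$ and equal to $1$ near their centers. Define
\begin{equation*}
V^\pm_\epsilon=Y^\pm\cap\{\Phi(s_0,s_1,w)=\epsilon\kappa s_2^D\}.
\end{equation*}
Where $\kappa=1$ this is the smooth complex surface $\{\Phi(x)=\epsilon\}$. Elsewhere it converges smoothly to $V^\pm$ as $\epsilon\to0$. The same holds with $\kappa$ replaced by $(1-u)\kappa+u$ for $u\in[0,1]$. So for small $\epsilon>0$, $V_\epsilon^\pm$ is isotopic through symplectic submanifolds to a smooth hypersurface section of degree $D$. Hence $(V^\pm_\epsilon,\omega^\pm)$ is symplectomorphic to $Z_D^\pm$.

Extend $\psi$ by the identity in the coordinates $x$ to a diffeomorphism $V_\epsilon^+\to V_\epsilon^-$. For small $\epsilon$, the path \eqref{Eq:Path} restricts to a path of symplectic forms on $V^+_\epsilon$. The class $[\theta_s]\in H^2(V^+_\epsilon;\mathbb R)$ is independent of $s$, because the homotopy $\pi_s$ is stationary on $\{|x|\leq\rho\}$. Therefore
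\begin{equation*}
[\omega^+]=[\theta_0]=[\theta_1]=[\psi^*\omega^-].
\end{equation*}
Every form in the path lies in a positive multiple of this class. Rescale and apply Moser's theorem.
\end{proof}

\section{Complete intersections}\label{Sec:CI}

\subsection{Monodromy of a hyperplane pencil}

Let $Z=X(\vec d)$ and put $k=\sigma_1-2$. In the chart $s_0=1$, a smooth fiber of a pencil is a curve $\{P_1=\dots=P_r=0\}\subset\C^{r+1}$. Its residue $1$-form has no zeros there, and vanishes to order $k$ at each of the $\delta$ base points. In particular
\begin{equation}\label{Eq:Genus}
g=1+\tfrac12\delta k.
\end{equation}
Let $\xi$ be the associated framing of $F$. The top-degree parts of the $P_i$ do not depend on $t$. So neither do the leading terms of the residue form at the base points, and the monodromy lies in $\Mod(F,\xi)$.

\begin{thm}\label{Thm:Monodromy}
Suppose that some $d_i\geq5$. Then $Z$ and its pencil can be chosen so that the letters of $W$ are admissible twists which generate $\Mod(F,\xi)$.
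\end{thm}

Banerjee and Salter \cite{BS} computed the monodromy of closed complete intersection curves, also by means of \cite{CS}. We need a version relative to the base locus, and give a direct proof.

\begin{proof}
Vanishing cycles have winding number zero, since the residue form of $\{uv=\epsilon\}$ is $du/u$. By Lefschetz theory their classes span $H_1(\Fbar)$ and are conjugate up to sign, so they are non-separating. It remains to prove generation. Assume that $d_1\geq5$ and that all $d_i\geq2$.

\emph{Step 1: reduction to an affine space of curves.} Use coordinates $(y,z_1,\dots,z_r)$ on $\C^{r+1}$, with $y=s_2/s_0$. Let $\mathcal P$ be the affine space of tuples
\begin{equation*}
P_i=z_i^{d_i}-y^{d_i}+(\text{terms of degree}<d_i),\qquad 1\leq i\leq r.
\end{equation*}
Let $\Lambda\subset\Mod(F,\xi)$ be the monodromy group of the smooth curves in $\mathcal P$. By Zariski's theorem, $\Lambda$ is generated by finitely many loops in a general line $P+tQ$ in $\mathcal P$. The equations $P_i+tQ_i$ have degrees $d_i$ in $(y,z,t)$. A small general perturbation of them defines a smooth surface $Z$ on which $t$ is a Lefschetz pencil, and our loops persist. So it suffices to show that $\Lambda=\Mod(F,\xi)$.

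We will use one observation repeatedly. Suppose that a curve in $\mathcal P$ has isolated singularities and that, for some $i$, the surface $\{P_j=0,\ j\neq i\}$ is smooth. Adding a small general linear function to $P_i$ Morsifies all of the singularities, with distinct critical values. By then varying the constant term of $P_i$, we see that $\Lambda$ contains the geometric monodromy group of each individual singular point.

\emph{Step 2: a spine for $F$.} Take as reference curve
\begin{equation*}
z_i^{d_i}=p_i(y),\qquad 1\leq i\leq r,
\end{equation*}
where $p_i$ is monic of degree $d_i$ and $\prod p_i$ has simple roots. This is a branched cover of the $y$-line with group $A=\prod\Z/d_i$. Join a regular value to all of the roots by disjoint legs. The preimage $\Graph$ of this star is a ribbon graph whose thickening is $F$.

The vertices over the center are the \emph{sheets}, indexed by $v\in A$. Each vertex over a root of $p_i$ is joined to the $d_i$ sheets in a coset of $\Z/d_i$. Let $e_i$ be the standard generators of $A$. For a root $a$ of $p_i$, write $a(v)$ for the two-edge path from $v$ to $v+e_i$ lying over the leg of $a$. For distinct roots $a$ of $p_i$ and $b$ of $p_j$, define an embedded cycle
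\begin{equation*}
c(a,b;v)=\begin{cases} a(v)\,b(v)^{-1} & i=j,\\ a(v)\,b(v+e_i)\,a(v+e_j)^{-1}\,b(v)^{-1} & i\neq j.\end{cases}
\end{equation*}

Colliding $a$ with $b$ along their legs produces singularities of type $z_i^{d_i}=y^2$ or $z_i^{d_i}=z_j^{d_j}$. Their Milnor fibers retract onto the complete bipartite graphs lying over the two legs, and the $c(a,b;v)$ are Pham's vanishing cycles in these graphs \cite{Pham}. So they have winding number zero, and their twists lie in $\Lambda$ by Step 1.

Suppose that $a\neq a'$ are roots of $p_i$ and that $b$ is a root of $p_j$, with $j\neq i$. Then
\begin{equation}\label{Eq:Cross}
c(a,a';v)\cdot c(a,b;v)=\pm1.
\end{equation}
Indeed, the cycles share exactly the path $a(v)$. At both of its ends the first cycle continues over the leg of $a'$ and the second over the leg of $b$. The three legs have the same cyclic order at both ends, so the cycles cross once.

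\emph{Step 3: building the spine.} Let $\Graph_i\subset\Graph$ consist of the sheets with $v_j=0$ for all $j>i$, together with their edges over the roots of $p_1,\dots,p_i$. This graph is connected and $\Graph_r=\Graph$. Call a connected subgraph \emph{full} if $\Lambda$ contains the framed mapping class group of its thickening.

Colliding all of the roots of $p_1$ exhibits the thickening of $\Graph_1$ as a Milnor fiber of $z_1^{d_1}=y^{d_1}$. Its genus is at least $6$, so $\Graph_1$ is full by Theorem \ref{Thm:Framed}(3).

Now suppose that a cycle $c(a,b;v)$ meets a full subgraph containing $\Graph_1$ in a single path, and has intersection number $\pm1$ with a cycle in that subgraph. Then the union is full by Theorem \ref{Thm:Framed}(2). We pass from $\Graph_{i-1}$ to $\Graph_i$ by such additions.

Fix a root $a$ of $p_i$. The graph $\Graph_i$ contains translates of $\Graph_{i-1}$, the \emph{layers} $v_i=0,\dots,d_i-1$. Suppose that the layers up to $v_i=l$ have been added, along with the paths over $a$ which join them. To add the next layer, we use cycles $c(b,a;v)$ with $v$ in layer $l$ and $b$ a root of some $p_j$, $j<i$. Such a cycle consists of the path $b(v)$, its translate in layer $l+1$, and two paths over $a$.

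Order the vertices of layer $l+1$ which lie over roots so that each, after the first, shares an adjacent sheet with an earlier one. At a vertex over a root of $p_j$, add the cycles containing $d_j-1$ consecutive two-edge paths through it, in cyclic order. Start from a sheet which is already present, if there is one. Each new sheet arrives together with its path over $a$ to layer $l$. So at every stage the new part of the cycle is a single interval. By Equation \eqref{Eq:Cross}, the cycle meets $c(b,b';v)$ once, where $b'$ is another root of $p_j$. This last cycle lies in layer $l$.

After all of the layers have been added, only the edges over the roots $a'\neq a$ of $p_i$ are missing. For each such root and each coset of $\Z/d_i$ in $\Graph_i$, add $c(a,a';v)$ for $v_i=0,\dots,d_i-2$ in turn. Again the new part is a single interval. By Equation \eqref{Eq:Cross}, the cycle meets $c(a,b;v)$ once, where $b$ is a root of $p_1$. Hence $\Graph_i$ is full, and by induction $\Lambda=\Mod(F,\xi)$.
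\end{proof}

\subsection{Pencil pairs of complete intersections}

The size hypotheses which we have accumulated hold automatically.

\begin{lemma}\label{Lemma:Descartes}
Let $\vec d^{\,+}\neq\vec d^{\,-}$ have the same $\delta,\sigma_1,\sigma_2$. Then each has an entry which is at least $5$, and $g\geq31$.
\end{lemma}

\begin{proof}
Insert $1$s so that the multidegrees have equal length. The function
\begin{equation*}
\sum_i(d^+_i)^s-\sum_i(d_i^-)^s=\sum_m c_m m^s
\end{equation*}
has a double zero at $s=0$ and zeros at $s=1,2$. By Descartes' rule of signs, the sequence $(c_m)$ changes sign at least four times. So one multidegree has two different entries, of sizes at least $3$ and at least $5$. Thus $\delta\geq15$ and $k\geq4$, and $g\geq31$ by Equation \eqref{Eq:Genus}.

Suppose that $\vec d^{\,+}$, say, has no entry larger than $4$. Then $c_m\leq0$ for $m\geq5$, and the signs of $c_1,\dots,c_4$ must be $-,+,-,+$. But then $\prod d_i^-$ is divisible by a higher power of $3$ than $\prod d_i^+$.
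\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Main}]
Assume that $\vec d^{\,+}\neq\vec d^{\,-}$. By Lemma \ref{Lemma:Descartes}, we can choose $Z^\pm=X(\vec d^{\,\pm})$ and their pencils as in Theorem \ref{Thm:Monodromy}. The framed fibers $(F^\pm,\xi^\pm)$ have the same genus. Each has $\delta$ boundary components, all surrounding zeros of order $k$.

If $k$ is even, the framings determine the theta characteristics $\bigO_{\Fbar^\pm}(k/2)$. Their Arf invariants are the parities of their spaces of sections \cite{Atiyah, Johnson}. On a complete intersection surface $H^1(\bigO_Z(j))=0$ for all $j$, and $K_Z=\bigO_Z(k-1)$. By Serre duality,
\begin{equation*}
h^0(\bigO_{\Fbar}(k/2))=h^0(\bigO_Z(k/2))-h^0(\bigO_Z(k/2-1))\equiv\chi(\bigO_Z(k/2))\pmod 2.
\end{equation*}
By the Riemann-Roch and Noether formulas, the right-hand side depends only on $\delta,\sigma_1,\sigma_2$. So the Arf invariants agree.

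For either parity of $k$, Theorem \ref{Thm:Framed}(4) now provides a pencil pair $(Z^\pm,\phi)$ with $\phi^*\xi^-$ freely homotopic to $\xi^+$. The letters of $W^+$ and of $W^-$ then generate the same group $G=\Mod(F,\xi^+)$. The two words have the same product, and they have the same length because $\chi(Z^+)=\chi(Z^-)$. By Lemmas \ref{Lemma:H2} and \ref{Lemma:Powers}, $(W^+)^D$ and $(W^-)^D$ are Hurwitz equivalent for all large $D$. The first claim follows from Theorem \ref{Thm:Cabling} and Equation \eqref{Eq:ConeCI}.

For the examples, the tuples
\begin{equation*}
(2,2,2,5,8,8),\qquad (1,4,4,4,4,10)
\end{equation*}
both have product $2560$, sum $27$, and sum of squares $165$. For each $j=0,\dots,h-1$, choose one of them and multiply its entries by $11^j$. Concatenating gives $2^h$ distinct multidegrees with common $\delta,\sigma_1,\sigma_2$. A single large $D$ works for all of them.
\end{proof}

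\section{The $abc$-surfaces revisited}\label{Sec:abc}

We now prove Theorem \ref{Thm:abc}. As in \cite{CW}, we write two $abc$-surfaces as fiber sums which differ by a symmetry $\Psi$ of the fiber. The new point is to compare the factorizations on the affine fiber, as one does for a pencil pair. The points at infinity then sweep out a symplectic surface which is common to both manifolds. We use it to control the cohomology class.

\subsection{Factorizations on the marked fiber}

Fix $b\geq2$. Let $\mathcal Q$ be the space of pairs $(f,g)$ of polynomials in $y$ of degree at most $2b$. Let $\mathcal Q^\circ$ be the subset on which $fg$ has $4b$ distinct roots. A point of $\mathcal Q^\circ$ determines a curve $\{z^2=f,\ w^2=g\}$ of genus $4b-3$, which we mark at its four points over $y=\infty$.

The complement of $\mathcal Q^\circ$ has five irreducible components, whose meridians act as follows.
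\be
\item The discriminant of $f$, or of $g$, gives Dehn twists along two disjoint curves.
\item The resultant of $f$ and $g$ gives one Dehn twist.
\item The leading coefficient of $f$, or of $g$, gives half twists along two disjoint arcs.
\ee

Let $\pi:S_{a,b,c}\to\Proj^1$ be the projection to the $x$-line, and let $C$ be the preimage of $\{y=\infty\}$. For general equations, $C$ is a smooth multisection with $C^2=0$, and only the above degenerations occur. Whenever a fiber contains two nodes, or two branch points of $\pi|_C$, add to $\pi$ a small cutoff function which is constant near one of them. This separates their critical values. A given K\"ahler form remains positive on the fibers, and $\pi$ remains holomorphic near these points. The pair $(\pi,C)$ is then described by a word of individual Dehn twists and half twists with trivial product.

Choose $f_0$ with $2b$ distinct positive roots and put $g_0(y)=f_0(-y)$. The corresponding marked curve $\Fbar$ has the symmetry
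\begin{equation*}
\Psi(y,z,w)=(-y,w,z).
\end{equation*}
For $a,c\geq1$, choose equations $(f(x),g(x))$ for $S_{a,b,c}$ with value $(f_0,g_0)$ at $x=0$. We take them to be a small general perturbation of a general line in $\mathcal Q$. By Zariski's theorem, loops in the $x$-line then generate $\pi_1(\mathcal Q^\circ)$. Let $W$ be the resulting word.

\begin{lemma}\label{Lemma:Sum}
There is a word $U$ with trivial product such that $S_{a+1,b,c}$ is described by $W\cdot U$ and $S_{a,b,c+1}$ is described by $W\cdot(\Psi U\Psi^{-1})$.
\end{lemma}

\begin{proof}
Let $\tilde f(x')$ be a general family of polynomials, quadratic in $x'$, with $\tilde f(0)=f_0$. Let $U$ be the word of the family $(\tilde f(x'),g_0)$. For small $\epsilon>0$ consider
\begin{equation*}
\left(f(x)+\tilde f(\epsilon/x)-f_0,\ g(x)\right).
\end{equation*}
Multiplying the first entry by $x^2$, which amounts to rescaling $z$, gives equations for $S_{a+1,b,c}$. For $|x|\geq\sqrt\epsilon$ this family is close to $(f,g)$. For $|x|\leq\sqrt\epsilon$ it is close to $(\tilde f,g_0)$ in the coordinate $x'=\epsilon/x$. So its word is $W\cdot U$.

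The formula for $\Psi$ carries $(\tilde f(x',y),g_0)$ to $(f_0,\tilde f(x',-y))$. Gluing in the latter family instead gives $S_{a,b,c+1}$.
\end{proof}

\begin{lemma}\label{Lemma:Psi}
The group $G$ generated by the letters of $W$ contains $\Psi$.
\end{lemma}

\begin{proof}
The $x$-line meets all five components of $\mathcal Q\setminus\mathcal Q^\circ$, and the meridians of each component are conjugate in $\pi_1(\mathcal Q^\circ)$. So $G$ contains the individual twists and half twists of every meridian.

Let $F$ be the complement of small disks around the marked points. Give it the framing $\xi$ of the form $dy/(zw)$, which vanishes to order $k=2b-2$ at each marked point. The real segments between consecutive roots of $f_0g_0$ lift to vanishing cycles. The middle segment lifts to one circle, and every other segment lifts to two. These circles form a spine of $F$. Their intersection graph is a star with four legs of length $2b-1$. By Theorem \ref{Thm:Framed}(1), $G$ contains the image of $\Mod(F,\xi)$.

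Label the marked points by the signs of $z/y^b$ and $w/y^b$. The half twists in $G$ include transpositions changing either sign at any given value of the other, and these generate $S_4$. By conjugation, $G$ contains a half twist exchanging any two given marked points.

A half twist between zeros of equal order preserves the free homotopy class of $\xi$. This is because a framing of a twice-punctured disk is determined, relative to the outer boundary, by its winding numbers around the punctures. The map $\Psi$ also preserves this class, since it changes $dy/(zw)$ by a sign. After multiplying $\Psi$ by half twists in $G$, we obtain a class which fixes each marked point. Lift it to $\Psi'\in\Mod(F)$.

On the subgroup of $\Mod(F)$ preserving the free homotopy class of $\xi$, the change in the relative class defines a homomorphism
\begin{equation*}
\nu\ \text{ to }\ \ker\left(H^1(F,\partial F)\to H^1(F)\right)=\Z^4/\Z(1,1,1,1),
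\end{equation*}
whose kernel is $\Mod(F,\xi)$. A Dehn twist changes the winding number of an arc crossing its curve once by the winding number of that curve. So the $i$th boundary twist has $\nu=\pm(k+1)e_i$. The twist along a curve surrounding an arc from the $i$th marked point to the $j$th has $\nu=\pm(2k+1)(e_i+e_j)$.

On the marked surface, twists of the first kind are trivial and twists of the second kind are squares of half twists. So all of these values are attained on the preimage of $G$. They generate every $e_i+e_j$, hence every $2e_i$, and hence every $e_i$ because $k+1$ is odd. We can therefore multiply $\Psi'$ by an element of the preimage of $G$ so that it lies in $\Mod(F,\xi)$. Thus $\Psi\in G$.
\end{proof}

\subsection{Correcting the cohomology class}

The last step is an instance of inflation, as in \cite{McDuff}.

\begin{proof}[Proof of Theorem \ref{Thm:abc}]
It suffices to compare $S^+=S_{a+1,b,c}$ with $S^-=S_{a,b,c+1}$ for $a,c\geq1$. Let $\omega^\pm$ be the K\"ahler forms. By Lemmas \ref{Lemma:Sum}, \ref{Lemma:Psi}, and \ref{Lemma:Auroux}(2), the two words are Hurwitz equivalent. So there is an isomorphism of fibrations $\psi:S^+\to S^-$ which is holomorphic near the critical points and takes $C=C^+$ to $C^-$.

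Let $\theta$ be the pullback to $S^+$ of an area form on the base with total area $1$. Writing $[C]$ for the Poincar\'e dual of $C$, we have
\begin{equation*}
[\omega^+]=[\psi^*\omega^-]=p[\theta]+q[C].
\end{equation*}
Both forms are positive on the fibers and on $C$, and both are K\"ahler near the critical points. By the computation in Equation \eqref{Eq:Thurston}, the piecewise linear path
\begin{equation*}
\omega^+\ \rightsquigarrow\ \omega^++N\theta\ \rightsquigarrow\ \psi^*\omega^-+N\theta\ \rightsquigarrow\ \psi^*\omega^-
\end{equation*}
is symplectic for large $N$. Parameterize it smoothly as $\omega_s$, $s\in[0,1]$. Then $[\omega_s]=(p+N_s)[\theta]+q[C]$, where $N_s\geq0$ and $N_0=N_1=0$. Since $\theta|_C\geq0$, the surface $C$ is symplectic for every $\omega_s$.

As $C^2=0$, the symplectic neighborhood theorem gives a smooth family of tubular neighborhoods of $C$ on which $\omega_s$ is a product form on $C$ times a small disk. Let $\eta_s$ be the pullback of a non-negative, compactly supported $2$-form of integral $1$ on the disk. Then $[\eta_s]=[C]$, and $\omega_s+\lambda\eta_s$ is symplectic for every $\lambda\geq0$. The forms
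\begin{equation*}
\frac{p}{p+N_s}\left(\omega_s+\frac{qN_s}{p}\,\eta_s\right)
\end{equation*}
are symplectic, lie in the fixed class $p[\theta]+q[C]$, and join $\omega^+$ to $\psi^*\omega^-$. Moser's theorem completes the proof.
\end{proof}

\end{document}
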